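\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cl}{\mathcal L}
\newcommand{\cs}{\mathcal S}
\newcommand{\ct}{\mathcal T}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}

\begin{document}

\title[The global branch of periodic waves]{The global branch of periodic waves for the planar NLS and ZK equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Dancer's waves, the positive solutions of $-\Delta u+u=u^p$ in the plane which decay in one variable and are periodic, even and single-crested in the other. For every $p>1$ we show that they form exactly one real-analytic curve, without branch points, which joins the line soliton to the radial ground state. A wave is determined by its period and its height, and it is non-degenerate except at finitely many points of the curve. To our knowledge, such a description was available only for $p=3$. As an application, for $1<p<3$ and at every mass, each transversely modulated energy minimizer on the cylinder $\R\times\mathbb T$ is non-degenerate and orbitally stable.
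\end{abstract}

\maketitle

\section{Introduction}
Consider the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\psi_t+\Delta\psi+|\psi|^{p-1}\psi=0,\qquad p>1,
\end{equation}
and the Zakharov--Kuznetsov equation (ZK)
\begin{equation}\label{zk}
\psi_t+\p_x(\Delta\psi+\psi^2)=0,
\end{equation}
in two space variables $(x,y)$, with $\psi$ periodic in $y$. Positive standing waves $e^{i\omega t}\vp$ of \eqref{nls}, and positive traveling waves $\vp(x-\omega t,y)$ of \eqref{zk} when $p=2$, lead after a scaling to the profile equation
\begin{equation}\label{eq}
\Delta u=h(u),\qquad h(u):=u-u^p .
\end{equation}
Two solutions are classical. One is the radial ground state $Q$, \cite{GNN,Kw}. The other is the line soliton
$$
w(x)=\Big(\frac{p+1}{2}\Big)^{\frac1{p-1}}\operatorname{sech}^{\frac2{p-1}}\Big(\frac{p-1}{2}x\Big).
$$
Dancer \cite{D} discovered that $y$-periodic solutions bifurcate from $w$ at the half period $L_*=2\pi/\sqrt{(p-1)(p+3)}$. They belong to the following class.

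\begin{definition}
A \emph{Dancer wave} with half period $L$ is a positive classical solution of \eqref{eq} which is even in $x$ and in $y$, is $2L$-periodic in $y$, tends to zero uniformly as $|x|\to\infty$, and satisfies $u_x<0$ for $x>0$ and $u_y<0$ for $0<y<L$.
\end{definition}

Attached to such a wave are its height $M=\max u=u(0,0)$, its Hamiltonian
$$
H=\int_\R\Big(\frac{u_x^2-u_y^2}{2}+\frac{u^2}{2}-\frac{u^{p+1}}{p+1}\Big)dx,
$$
which does not depend on $y$, \cite{GMX}, and the linearized operator $\cl=-\Delta+h'(u)$ on the cylinder $\R\times(\R/2L\mathbb Z)$. We call $u$ \emph{non-degenerate} if the $L^2$ kernel of $\cl$ is $\operatorname{span}[u_x,u_y]$.

These waves play for \eqref{eq} the role that Delaunay surfaces play for constant mean curvature, and they serve as the ends of more complicated entire solutions, \cite{DKPW,M}. Waves of large period, close to a row of copies of $Q$, were constructed by Malchiodi \cite{M}. Solutions with prescribed Hamiltonian were obtained in \cite{AM}, and there are no waves with $L\le L_*$, \cite{DEL}. Allain and Beaulieu \cite{AB} used degree theory to place all Dancer waves on the continuum that bifurcates from $w$. A continuum may branch, however, and degree theory does not decide whether this one is a single curve.

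Very recently, Wei and Yang \cite{WY} settled the cubic case. Their Theorem 1.1 states that \emph{for $p=3$, the Hamiltonian is a bijection from the set of Dancer waves onto $(0,4/3)$}, and that the period is a strictly decreasing analytic function of $H$. They also classify all positive solutions that decay in $x$. Their proof relies on complete monotonicity properties and estimates derived for the cubic nonlinearity. Our main result describes the set of Dancer waves for all powers.

\begin{theorem}\label{main}
Let $p>1$. The set of all Dancer waves is a single regular real-analytic curve $t\mapsto(L(t),u_t)$, $0<t<\infty$. As $t\to0$, $L(t)\to L_*$ and $u_t\to w$. As $t\to\infty$, $L(t)\to\infty$ and $u_t\to Q$ locally uniformly. In addition:
\begin{enumerate}
\item The map $t\mapsto(L(t),M(t))$ is an injective immersion. In particular, a Dancer wave is determined by its period and its height.
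\item $L'(t)$ and $H'(t)$ never vanish simultaneously, and $L'$ has at most finitely many zeros.
\item $u_t$ is non-degenerate if $L'(t)\ne0$. If $L'(t)=0$, then $\ker\cl$ has exactly one more dimension.
\end{enumerate}
\end{theorem}

{\bf Remarks:}
\begin{itemize}
\item Thus there is no secondary bifurcation within the class of Dancer waves, at any amplitude and for any $p$. The topology on this class is specified in Section \ref{setting}.
\item We do not prove that $L$ or $H$ is monotone along the curve, and we do not treat solutions outside Definition 1. For $p=3$, the results of \cite{WY} are therefore stronger than Theorem \ref{main}.
\item The italicized statement from \cite{WY} is used once, in Section \ref{global}, as the starting point of a homotopy in $p$ that excludes closed loops.
\end{itemize}

Our second result concerns stability. Let $1<p<3$, $\mathbb M=\R\times(\R/2\mathbb Z)$, and
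\begin{equation}\label{min}
m(\lambda)=\inf\Big\{\mathcal E[\vp]:=\int_{\mathbb M}\frac{|\nabla\vp|^2}{2}-\frac{|\vp|^{p+1}}{p+1}\ :\ \vp\in H^1(\mathbb M),\ \|\vp\|_{L^2}^2=\lambda\Big\}.
\end{equation}
Terracini, Tzvetkov and Visciglia \cite{TTV} proved that, for each $\lambda>0$, every minimizing sequence has a subsequence which converges in $H^1$ after translations. They also showed that the minimizers depend on $y$ once $\lambda$ exceeds a threshold. This gives the stability of the \emph{set} of minimizers. The stability of an individual modulated wave has been studied near the bifurcation point, \cite{Y1,Y2}. The next theorem has no restriction on the mass.

\begin{theorem}\label{stab}
Let $1<p<3$, $\lambda>0$, and let $\vp$ be a minimizer of \eqref{min} that depends on $y$. Up to phase, translation and scaling, $\vp$ is a non-degenerate Dancer wave. Its orbit $\{e^{i\theta}\vp(\cdot+a)\}$ is isolated in the set of minimizers, and it is stable. That is, for each $\epsilon>0$ there is $\delta>0$ such that every solution $\psi\in C([0,T),H^1(\mathbb M))$ of \eqref{nls} which conserves mass and energy, and has $\|\psi(0)-\vp\|_{H^1}<\delta$, stays within $H^1$ distance $\epsilon$ of the orbit. For $p=2$ and $\vp>0$, the same holds for real solutions of \eqref{zk} and the orbit $\{\vp(\cdot+a)\}$.
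\end{theorem}

Let us describe the main step. We must show that the space of first variations $v$ of a wave, with the period allowed to vary, is one dimensional. Each $v$ produces variations $\dot L$ and $\dot H$, and by Green's formula the product $\dot L\dot H$ cannot take both signs on this space. We find two points at which the vanishing of $v$ forces opposite signs. If $v(0,0)=0$, a nodal domain argument gives $\dot L\dot H>0$. If $v(x_0,0)=0$, where $x_0$ maximizes $x(u^p-u)(x,0)$, then $\dot L\dot H<0$. A space of dimension two would contain variations of both kinds.

The second implication rests on a positivity property of the one dimensional operator $-\p_x^2+h'(u(x,0))$. The idea of studying this operator comes from \cite{WY}, where for $p=3$ it is shown to be positive on the orthogonal complement of $u_{yy}(\cdot,0)$. We impose a point constraint instead, and an explicit Riccati supersolution then handles all $p$ at once.

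Section \ref{prelim} collects a priori bounds and the functional setting. The one dimensional inequality is proved in Section \ref{crest} and the two sign rules in Section \ref{nondeg}. Theorems \ref{main} and \ref{stab} are proved in Sections \ref{global} and \ref{orbital}.

\section{Preliminaries}\label{prelim}
A Dancer wave $u$ is real-analytic. Comparison with exponentials gives
$$u(0,L)e^{-|x|}\le u\le C_\theta e^{-\theta|x|}\qquad\text{for all }\theta<1.$$
Harnack's inequality and interior estimates give $|\nabla u|+|D^2u|\le Cu$. In particular, $h''(u)\nabla u$ is bounded even if $p<2$.

We work in $\Omega=(0,\infty)\times(0,L)$. Its closed sides are called the \emph{axis} ($x=0$), the \emph{bottom} ($y=0$) and the \emph{top} ($y=L$). Let
$$
q[\vp]=q_u[\vp]=\int_\Omega|\nabla\vp|^2+h'(u)\vp^2,\qquad \vp\in H^1(\Omega).
$$

\subsection{Positivity and a priori bounds}
Part (4) of the next lemma and the proof of the decay in Lemma \ref{bounds} follow \cite[Lemmas 4.2 and 2.4]{WY}, where $p=3$.

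\begin{lemma}\label{pos}
Let $u$ be a Dancer wave.
\begin{enumerate}
\item If $\vp=0$ on the axis, then $q[\vp]\ge0$, with equality only for multiples of $u_x$.
\item If $\vp=0$ on the bottom and on the top, then $q[\vp]\ge0$, with equality only for multiples of $u_y$.
\item $u_{yy}(x,0)<0<u_{yy}(x,L)$ for all $x$, and $u(0,0)>1$.
\item $-xu_{yy}(x,0)\le-u_x(x,0)$ for $x\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions $-u_x$ and $-u_y$ are positive eigenfunctions, with eigenvalue zero, of the mixed Dirichlet--Neumann problems in (1) and (2). So zero is the lowest eigenvalue of each problem, and it is simple. Hopf's lemma for $-u_y$ gives the signs in (3), and then $h(u(0,0))=\Delta u(0,0)<0$.

The function $\rho=xu_y-yu_x$ solves $\cl\rho=0$. It vanishes on the axis and on the bottom, and it is non-negative on the top. Its negative part $\rho_-$ thus lies in $H^1_0(\Omega)$ and has $q[\rho_-]=0$. By (1), $\rho_-=0$. Hence $\rho_y(x,0)\ge0$, which is (4).
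\end{proof}

From now on, $I\subset(1,\infty)$ denotes a compact interval.

\begin{lemma}\label{bounds}
Uniformly over all Dancer waves with $p\in I$, we have $u\le C$, $L\ge1/C$, $u\le C_\theta e^{-\theta|x|}$ for $\theta<1$, and
\begin{equation}\label{decay}
\sup\{u(x,y):\ x^2+y^2\ge R^2,\ |y|\le L\}\to0\qquad\text{as }R\to\infty .
\end{equation}
\end{lemma}
\begin{proof}
If the heights were unbounded, rescaling at the origin would give a solution of $-\Delta\bar u=\bar u^p$ in $\R^2$ with $0\le\bar u\le\bar u(0)=1$. This is impossible, as bounded superharmonic functions in the plane are constant. The bound on $L$ follows from $q[u_y]=0$ and Poincar\'e's inequality in $y$.

Suppose that \eqref{decay} fails. By monotonicity, there are waves $u_n$ and $\delta>0$ such that either $u_n(x_n,0)\ge\delta$ with $x_n\to\infty$, or $u_n(0,y_n/2)\ge\delta$ with $L_n\ge y_n\to\infty$. Translate these points to the origin and pass to a limit $\bar u$, a bounded positive solution in $\R^2$. Since $-\p_xu_n$, respectively $-\p_yu_n$, is a positive solution of the linearized equation on larger and larger discs, $-\Delta+h'(\bar u)\ge0$ on $\R^2$. Testing with $\chi\bar u$ yields
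$$(p-1)\int\chi^2\bar u^{p+1}\le\int\bar u^2|\nabla\chi|^2 .$$
Logarithmic cutoffs $\chi$ give a contradiction. The exponential bound follows from \eqref{decay} by comparison.
\end{proof}

\subsection{The functional setting}\label{setting}
Put $U(x,\eta)=u(x,L\eta)$. Let $X_r$ be the space of continuous functions, even in both variables and $2$-periodic in $\eta$, with finite norm $\sup e^{r|x|}|U|$. Let $X=X_1$, and let $\mathcal O\subset X$ be the open set where $\inf e^{|x|}U>0$. Define
$$
F(p,L,U)=U-K_L(U^p),\qquad K_L=(1-\p_x^2-L^{-2}\p_\eta^2)^{-1}.
$$
We regard the Dancer waves as a set $\cs_p$ of pairs $(L,U)\in(0,\infty)\times X$, and we put $\overline\cs_p=\cs_p\cup\{(L_*,w)\}$.

\begin{lemma}\label{local}
\begin{enumerate}
\item $F:(1,\infty)\times(0,\infty)\times\mathcal O\to X$ is real-analytic, and $D_UF$ is a compact perturbation of the identity.
\item The Dancer waves form a relatively open subset of the zero set of $F$.
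\item Near each point $(p,L_*,w)$, the sets $\overline\cs_p$ are parametrized analytically by $(p,s)$, $0\le s<s_0$, with $s=0$ corresponding to $(L_*,w)$. The parametrization extends analytically to $|s|<s_0$.
\item For each $L_1$, the set $\{(p,L,U):p\in I,\ (L,U)\in\overline\cs_p,\ L\le L_1\}$ is compact.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix $r>1$. Writing $U^p=e^{-p|x|}\exp(p\log(e^{|x|}U))$ shows that $(p,U)\mapsto U^p\in X_r$ is analytic for $p>r$. Next,
$$K_L=\int_0^\infty e^{-\tau}e^{\tau\p_x^2}e^{\tau L^{-2}\p_\eta^2}\,d\tau .$$
For complex $L$ near the positive axis, the last factor is holomorphic in $L$ and bounded on continuous periodic functions, uniformly in $\tau$. Thus $\sup_\eta|K_Lg|\le Ce^{-|x|}*\sup_\eta|g|$, and $K_L:X_r\to X$ is analytic in $L$.

Multiplication by $U^{p-1}$, as a map $X\to X_r$, is a norm limit of multiplications by compactly supported functions. If $|g|\le1$ and $g$ is supported in $|x|\le R$, then $K_Lg$ is bounded in $C^1$. By Fourier expansion in $\eta$, it equals $c(g)e^{-|x|}+O(e^{-\sqrt{1+\pi^2/L^2}|x|})$, uniformly in $g$. Such functions form a precompact set in $X$, which proves (1).

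(2) A Dancer wave satisfies $U=K_L(U^p)$ with $U^p\in X_r$ for $r<p$, so $U\in\mathcal O$. For a nearby zero of $F$, the derivatives $u_x,u_y$ are again null functions of the two mixed problems of Lemma \ref{pos}. The essential spectra lie in $[1,\infty)$, and by continuity only the lowest eigenvalue can be near zero. Hence $u_x$ and $u_y$ have a strict sign, which is negative by closeness.

(3) On even functions, $-\p_x^2+h'(w)$ has the eigenvalue $-\pi^2/L_*^2$, with eigenfunction $w^{(p+1)/2}$, and the rest of its spectrum is positive. So $\ker D_UF$ at $(L_*,w)$ is spanned by $w^{(p+1)/2}\cos\pi\eta$, and the eigenvalue $\pi^2(L^{-2}-L_*^{-2})$ crosses zero transversally. By the theorem of Crandall and Rabinowitz \cite{CR}, with $p$ as a parameter, the nearby zeros of $F$ other than $U=w$ form an analytic family $U=w+s\,w^{(p+1)/2}\cos\pi\eta+o(s)$. The argument in (2) shows that these are Dancer waves exactly when $s>0$.

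(4) By Lemma \ref{bounds} and elliptic estimates, a sequence of Dancer waves in this set has a subsequence converging in $C^2_{loc}$. Then $U_n^{p_n}$ converges in $X_r$ for some $r>1$, so $U_n$ converges in $X$. The limit has $u(0,0)\ge1$. By the strong maximum principle, it is either a Dancer wave or independent of $y$. In the second case it is $w$. The lowest eigenvalue of the problem in Lemma \ref{pos}(2) is zero for all $n$, hence also in the limit, and this forces $L=L_*$.
\end{proof}

\subsection{Waves of large period}
\begin{lemma}\label{large}
If $p_n\to p$ in $I$ and $L_n\to\infty$, then the corresponding Dancer waves converge locally uniformly to $Q$. There is $L_1$ such that, for $p\in I$ and $L\ge L_1$, there is at most one Dancer wave with half period $L$, and for this wave $\ker\cl$ contains no non-zero function even in both variables.
\end{lemma}
\begin{proof}
By Lemma \ref{bounds}, every limit is a positive even solution that tends to zero at infinity. It equals $Q$ by \cite{GNN,Kw}.

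If the second claim fails along $L_n\to\infty$, let $d_n$ be the difference of two waves, or an even element of the kernel, normalized by $\|d_n\|_\infty=1$. Then $-\Delta d_n+d_n=V_nd_n$, where $V_n\to pQ^{p-1}$ locally uniformly. At a maximum point of $|d_n|$ in $|y|\le L_n$ we have $V_n\ge1$, so these points stay bounded by \eqref{decay}. In the limit we get a bounded, non-zero solution of $-\Delta d+h'(Q)d=0$, even in both variables. But all bounded solutions are combinations of $Q_x$ and $Q_y$, \cite{Kw,W}.
\end{proof}

\section{The operator on the crest line}\label{crest}
Let $u$ be a Dancer wave, and put $f(x)=u(x,0)$ and $k(x)=-u_{yy}(x,0)$. By \eqref{eq} and Lemma \ref{pos},
\begin{equation}\label{slice}
f''=h(f)+k,\qquad f(0)>1,\qquad 0<xk\le-f'\quad\text{for }x>0 .
\end{equation}
Only these relations and the decay of $f$ are used in this section.

\begin{proposition}\label{gap}
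There is $x_0>0$ such that every $\vp\in H^1(0,\infty)$ with $\vp(x_0)=0$ satisfies
$$
\int_0^\infty(\vp')^2+h'(f)\vp^2\,dx\ge0 .
$$
\end{proposition}
\begin{proof}
We write $h,h'$ for $h(f),h'(f)$. Define $x_1$ by $f(x_1)=1$, so that $h<0$ on $[0,x_1)$ and $h>0$ on $(x_1,\infty)$. On $[0,x_1]$ introduce
$$
\zeta=-\frac{xf'}{f},\qquad B=\frac{f^{p-1}-1}{pf^{p-1}-1}.
$$
By \eqref{slice},
$$
\zeta'=\frac{(-f'-xk)-xh}{f}+\frac{x(f')^2}{f^2}>0\qquad\text{on }(0,x_1].
$$
So $\zeta$ increases strictly from $0$. The function $B$ decreases strictly to $B(x_1)=0$. Hence there is a unique $x_0\in(0,x_1)$ with $\zeta(x_0)=B(x_0)=:\beta>0$. Put $W=xf'+\beta f=f(\beta-\zeta)$, and note that
$$h-\beta fh'=f(pf^{p-1}-1)(\beta-B).$$
Both functions change sign on $[0,x_1]$ at $x_0$ only, in opposite directions. Therefore
\begin{equation}\label{sign}
\frac{h-\beta fh'}{W}<0\qquad\text{on }[0,x_1]\setminus\{x_0\}.
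\end{equation}
Now define
$$
\mu=\frac{xh}{W}\quad\text{on }[0,x_1]\setminus\{x_0\},\qquad\qquad \mu=\frac{h}{f'}\quad\text{on }[x_1,\infty).
$$
Both expressions vanish at $x_1$. So $\mu$ is locally Lipschitz away from $x_0$, and $\mu(0)=0$. We claim that
\begin{equation}\label{ric}
\mu'+\mu^2\le h'\qquad\text{a.e.}
\end{equation}
On $(0,x_1)$, we use $xf'=W-\beta f$ and $W'=xh+xk+(1+\beta)f'$ to compute
$$
\mu'+\mu^2-h'=\frac{h-\beta fh'}{W}+\frac{xh\,\big(-xk-(1+\beta)f'\big)}{W^2}.
$$
The first term is negative by \eqref{sign}. The second is negative because $h<0$ and $-xk-f'\ge0$. On $(x_1,\infty)$,
$$
\mu'+\mu^2-h'=\frac{h(h-f'')}{(f')^2}=-\frac{hk}{(f')^2}<0 .
$$
This proves \eqref{ric}. For $\vp\in C^1_c([0,\infty)\setminus\{x_0\})$, an integration by parts gives
$$
\int_0^\infty(\vp')^2+h'\vp^2=\int_0^\infty(\vp'-\mu\vp)^2+(h'-\mu'-\mu^2)\vp^2\ge0 .
$$
Such functions are dense in $\{\vp\in H^1(0,\infty):\vp(x_0)=0\}$.
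\end{proof}

\section{Non-degeneracy of the waves}\label{nondeg}
\subsection{First variations}
Fix a Dancer wave $u$. Let $H^2_e$ be the space of $H^2$ functions on the cylinder which are even in both variables, and let
$$
\ct=\Big\{(\ell,z)\in\R\times H^2_e:\ \cl z=-\frac{2\ell}{L}u_{yy}\Big\}.
$$
Differentiating the equation for $U$ shows that every element $(\ell,Z)$ of $\ker D_{(L,U)}F$ gives an element of $\ct$, with $z(x,y)=Z(x,y/L)$.

For $(\ell,z)\in\ct$, put $v=z-\frac\ell L\,y\,u_y$. This function is real-analytic and even in both variables. It decays exponentially in $x$, together with its derivatives up to order two. Since $\cl(yu_y)=-2u_{yy}$,
\begin{equation}\label{var}
\cl v=0,\qquad v_y(x,0)=0,\qquad v_y(x,L)=-\ell\,u_{yy}(x,L).
\end{equation}
By Lemma \ref{pos}(3), $v$ determines $(\ell,z)$, so we simply write $v\in\ct$. As $v$ and $u_y$ solve the same equation, the quantity
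\begin{equation}\label{Hdot}
\dot H=2\int_0^\infty(vu_{yy}-u_yv_y)\,dx
\end{equation}
is independent of $y$. At $y=0$ it equals $2\int_0^\infty(f'z_x+h(f)z)\,dx$, the first variation of $H$. Evaluating it at $y=L$ and using Green's formula in $\Omega$, we obtain for $v,v_1,v_2\in\ct$
\begin{equation}\label{green}
q[v]=-\tfrac12\,\ell\dot H,\qquad\qquad \ell_1\dot H_2=\ell_2\dot H_1 .
\end{equation}

\subsection{The first sign rule}
The next proof uses a monotone quantity of the type found in \cite{CS,FLS}.

\begin{lemma}\label{rule1}
If $0\ne v\in\ct$ and $v(x_0,0)=0$, then $\ell\dot H<0$.
\end{lemma}
\begin{proof}
Let $E(y)=\int_0^\infty(v_x^2-v_y^2+h'(u)v^2)\,dx$. Since $\cl v=0$,
$$
E'(y)=\int_0^\infty h''(u)\,u_y\,v^2\,dx\ge0\qquad\text{for }0<y<L,
$$
because $h''<0$ and $u_y<0$. Moreover, $E'\not\equiv0$. By Proposition \ref{gap} and $v_y(\cdot,0)=0$, we have $E(0)\ge0$. Hence
$$q[v]=\int_0^LE\,dy+2\int_\Omega v_y^2>0,$$
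and \eqref{green} applies.
\end{proof}

\subsection{The second sign rule}
A \emph{nodal domain} of $v\in C(\overline\Omega)$ is a connected component of $\{v\ne0\}$ in $\overline\Omega$. Suppose that $v\not\equiv0$ is analytic, is even in both variables, solves $\Delta v=cv$ with $c$ bounded, and vanishes at the origin. Its leading Taylor polynomial is then harmonic and even, so in polar coordinates
\begin{equation}\label{taylor}
v=a\,r^{2n}\cos2n\theta+O(r^{2n+1}),\qquad a\ne0,\quad n\ge1 .
\end{equation}

\begin{lemma}\label{top}
Let $v\in C(\overline\Omega)$ satisfy \eqref{taylor}. Assume that each nodal domain meets the bottom or the top, and that each nodal domain which misses the axis meets the top. Then each nodal domain which meets the bottom misses the axis.
\end{lemma}
\begin{proof}
Let $D_0$ and $D_1$ be the nodal domains that contain short initial pieces of the rays $\theta=0$ and $\theta=3\pi/(8n)$. They are distinct, since $v$ has opposite signs on them.

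Suppose that $D_1$ meets the bottom at $(b,0)$. There is a simple arc from the origin to $(b,0)$ whose interior lies in $D_1\cap\Omega$. It separates the segment $(0,b)\times\{0\}$ from the axis and from the top. The domain $D_0$ meets this segment and avoids the arc. So $D_0$ misses both the axis and the top, contrary to the assumption.

Thus $D_1$ misses the bottom and meets the top, at some point $(b,L)$ with $b>0$. A simple arc from the origin to this point, with interior in $D_1\cap\Omega$, separates $(0,\infty)\times\{0\}$ from the axis. A nodal domain that meets the bottom is different from $D_1$. It therefore avoids the arc and misses the axis.
\end{proof}

\begin{lemma}\label{rule2}
If $0\ne v\in\ct$ and $v(0,0)=0$, then $\ell\dot H>0$.
\end{lemma}
\begin{proof}
By \eqref{taylor}, $v$ changes sign in $\Omega$. So for a nodal domain $D$, the function $v_D=v\mathbf 1_D\in H^1(\Omega)$ is not a multiple of $u_x$ or of $u_y$. Testing \eqref{var} with $v_D$ gives
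$$
q[v_D]=-\ell\int_0^\infty v_D(x,L)\,u_{yy}(x,L)\,dx .
$$
If $D$ missed both the bottom and the top, then $q[v_D]=0$, contradicting Lemma \ref{pos}(2). If $D$ misses the axis, then $q[v_D]>0$ by Lemma \ref{pos}(1). Since $u_{yy}(x,L)>0$, in this case $D$ meets the top and $\ell v<0$ in $D$.

Lemma \ref{top} now shows that $\ell v<0$ in every nodal domain that meets the bottom, and by \eqref{taylor} there is at least one such domain. As $u_{yy}(x,0)<0$,
$$\ell\dot H=2\int_0^\infty\ell\,v(x,0)\,u_{yy}(x,0)\,dx>0 .\qedhere$$
\end{proof}

The same argument applies to the difference of two waves.

\begin{lemma}\label{inj}
Two Dancer waves with the same $p$, $L$ and $M$ coincide.
\end{lemma}
\begin{proof}
Otherwise $d=u_1-u_2$ satisfies \eqref{taylor}. Let $D$ be a nodal domain in which $d>0$. By the strict convexity of $s\mapsto s^p$,
$$
q_{u_1}[d\mathbf 1_D]=\int_D(u_1^p-u_2^p-pu_1^{p-1}d)\,d<0 .
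$$
If $d<0$ in $D$, the same holds for $q_{u_2}$. By Lemma \ref{pos}, every nodal domain meets the axis, and also the bottom or the top. Since some nodal domain meets the bottom, this contradicts Lemma \ref{top}.
\end{proof}

\subsection{Non-degeneracy: conclusion}
\begin{proposition}\label{reg}
At every Dancer wave, $\dim\ct=1$ and $D_{(L,U)}F$ is onto. If $0\ne v\in\ct$ has $\ell=0$, then $v(0,0)\ne0$ and $L\dot H=4\int_\Omega vu_{yy}\ne0$.
\end{proposition}
\begin{proof}
If $\dim\ct\ge2$, there are non-zero $v_1,v_2\in\ct$ with $v_1(x_0,0)=0$ and $v_2(0,0)=0$. Lemmas \ref{rule1} and \ref{rule2} and \eqref{green} give
$$
0>(\ell_1\dot H_1)(\ell_2\dot H_2)=(\ell_1\dot H_2)^2,
$$
which is absurd. So $\dim\ct\le1$. The operator $D_{(L,U)}F$ is Fredholm of index one, and its kernel embeds in $\ct$. Hence $\dim\ct=1$ and the operator is onto.

Now let $\ell=0$. Then $v(0,0)\ne0$ by Lemma \ref{rule2}. Since $\dim\ct=1$, the function $v$ spans the kernel of $\cl$ in $H^2_e$, and $\cl z=u_{yy}$ has no solution in $H^2_e$. By the Fredholm alternative, $\int_\Omega vu_{yy}\ne0$. Integrating \eqref{Hdot} over $0<y<L$, and then by parts in $y$, gives $L\dot H=4\int_\Omega vu_{yy}$.
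\end{proof}

\section{The global branch: proof of Theorem \ref{main}}\label{global}
\subsection{One arc and finitely many loops}
Let $I$ contain both $3$ and the given exponent. Enlarge the constant $L_1$ of Lemma \ref{large} so that $L_1>L_*$ for all $p\in I$. Put
$$\Sigma=\{(p,\xi):p\in I,\ \xi\in\overline\cs_p\}.$$
By Proposition \ref{reg}, Lemma \ref{local} and the analytic implicit function theorem, $\Sigma$ is covered by analytic charts with coordinates $(p,s)$, where $s$ ranges over an interval. In particular, each $\overline\cs_p$ is a one dimensional manifold whose only boundary point is $(L_*,w)$. By Lemma \ref{local}(4), $L$ is a proper function on it.

Let $\mathcal C_p$ be the component of $\overline\cs_p$ that contains $(L_*,w)$. Having exactly one boundary point, it is a half-line. By properness, $L\to\infty$ at its open end, so $L$ takes every value in $[L_1,\infty)$ on $\mathcal C_p$. By Lemma \ref{large}, the remainder $\mathcal R_p=\overline\cs_p\setminus\mathcal C_p$ lies in $\{L<L_1\}$. It is therefore a compact manifold without boundary, that is, a finite union of circles.

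\subsection{There are no loops}
We claim that both of the sets
$$
\mathcal C=\{(p,\xi):\xi\in\mathcal C_p\},\qquad \mathcal R=\{(p,\xi):\xi\in\mathcal R_p\}
$$
are open in $\Sigma$.

For $\xi\in\mathcal C_p$, cover the arc from $(L_*,w)$ to $\xi$ by a finite chain of charts. For $p'$ near $p$, the $p'$-slices of consecutive charts still intersect. So all points of $\Sigma$ near $(p,\xi)$ belong to $\mathcal C$.

Next, choose a bounded open neighborhood $N$ of the compact set $\mathcal R_p$ whose closure misses $\mathcal C_p$. By Lemma \ref{local}(4), for $p'$ near $p$ the set $\overline\cs_{p'}$ misses $\p N$. Also, its boundary point lies outside $N$. Hence $\overline\cs_{p'}\cap N\subset\mathcal R_{p'}$, and the claim follows.

Thus $\mathcal R$ is open, and it is compact by Lemma \ref{local}(4). Its projection to $I$ is therefore open and closed. For $p=3$, the continuous function $H$ is injective on $\cs_3$ by \cite[Theorem 1.1]{WY}, so $\cs_3$ contains no circle. Consequently $\mathcal R$ is empty, and $\overline\cs_p=\mathcal C_p$ for all $p\in I$.

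\subsection{Properties of the curve}
We have shown that $\cs_p$ is a single regular analytic curve, which we parametrize by $t\in(0,\infty)$. Its limits at the two ends are given by Lemmas \ref{local}(3) and \ref{large}. Since $U=K_L(U^p)$, the curve is also analytic with values in $H^2$, and $H(t)$ is analytic. Its tangent is a non-zero element $v\in\ct$, with
$$\ell=L'(t),\qquad v(0,0)=M'(t),\qquad \dot H=H'(t).$$
Lemma \ref{inj} and Proposition \ref{reg} give (1) and the first part of (2).

Since $\dim\ct=1$, the kernel of $\cl$ in $H^2_e$ is trivial if $L'(t)\ne0$ and one dimensional if $L'(t)=0$. By Lemma \ref{pos}(1), an element of $\ker\cl$ which is odd in $x$ and has a parity in $y$ is a multiple of $u_x$ in $\Omega$. Such an element is therefore a multiple of $u_x$ if it is even in $y$, and zero if it is odd in $y$. By Lemma \ref{pos}(2), an element which is even in $x$ and odd in $y$ is a multiple of $u_y$. This proves (3).

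Finally, $L$ is analytic and non-constant, so the zeros of $L'$ are isolated. They do not accumulate at $t=0$, because $L$ is analytic across $s=0$ in the coordinate of Lemma \ref{local}(3). By Lemma \ref{large} and (3), there are none with $L\ge L_1$. So there are finitely many. \qed

\section{Orbital stability of the waves: proof of Theorem \ref{stab}}\label{orbital}
\subsection{The minimizers are Dancer waves}
If $\vp$ is a minimizer of \eqref{min}, so is $|\vp|$. It is positive and real-analytic, it tends to zero as $|x|\to\infty$, and $\vp=e^{i\theta}|\vp|$. So we may assume that $\vp>0$ and that its maximum is at the origin. It solves $-\Delta\vp+\omega\vp=\vp^p$, with
\begin{equation}\label{om}
\omega\lambda=\int_{\mathbb M}\vp^{p+1}-|\nabla\vp|^2>-2m(\lambda)>0 .
\end{equation}
Here $m(\lambda)<0$, as one sees by dilating a function of $x$ alone.

We use the standard polarization argument, \cite{BS}. Let $\sigma$ be a reflection $x\mapsto2a-x$ or $y\mapsto2a-y$. It exchanges two halves of $\mathbb M$. The function equal to $\max(\vp,\vp\circ\sigma)$ on one half and to $\min(\vp,\vp\circ\sigma)$ on the other is again a minimizer. It is therefore analytic, and so it equals $\vp$ or $\vp\circ\sigma$ everywhere. By the strong maximum principle, in each open half $\vp-\vp\circ\sigma$ is either identically zero or of a strict sign.

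In an open half that contains the origin, this forces $\vp\ge\vp\circ\sigma$. Varying $a$, we find that $\vp$ is even in both variables and non-increasing in $x>0$ and in $0<y<1$. If $\vp$ depends on $y$, both monotonicities are strict, by the strong maximum principle. Hence
$$
\vp(x,y)=L^{\frac2{p-1}}u(Lx,Ly),\qquad L=\sqrt\omega,
$$
where $u$ is a Dancer wave with half period $L$.

\subsection{Non-degeneracy of the minimizers}
By minimality, $\cl\ge0$ on $\{u\}^\perp$. Also $\cl u=-(p-1)u^p$, so $\langle\cl u,u\rangle<0$. As in the weak non-degeneracy lemma of Hakkaev and Stefanov \cite{HS}, these two facts imply $u\perp\ker\cl$. Indeed, if $v\in\ker\cl$ and $\langle v,u\rangle\ne0$, then some $z=u-cv$ is orthogonal to $u$, and $\langle\cl z,z\rangle=\langle\cl u,u\rangle<0$.

Suppose that $0\ne v\in\ker\cl\cap H^2_e$. Then $v\perp u$. From $\cl u=-(p-1)u^p$ and $\cl(xu_x)=-2u_{xx}$ we also get $v\perp u^p$ and $v\perp u_{xx}$. Hence $v$ is orthogonal to $u_{yy}=u-u^p-u_{xx}$, which contradicts Proposition \ref{reg}. By Theorem \ref{main}(3), $u$ is non-degenerate.

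\subsection{Isolation and stability}
The mass of the function on $\mathbb M$ that corresponds to $u_t$ is
$$
\Lambda(t)=L(t)^{\frac4{p-1}-2}\int_{\R\times(-L(t),L(t))}u_t^2 .
$$
This function is analytic. It tends to infinity as $t\to\infty$, since $p<3$ and $u_t\to Q$. So the solutions of $\Lambda(t)=\lambda$ are isolated.

Let $\vp_n\to\vp$ in $H^1$ be minimizers with mass $\lambda$. For large $n$ they depend on $y$, and so they correspond to parameters $t_n$ with $\Lambda(t_n)=\lambda$. By \eqref{om}, $L(t_n)\to L$. By Lemma \ref{local}(4), $t_n$ converges to the parameter of $u$, and hence equals it for large $n$. Thus the orbit of $\vp$ is isolated: for all small $\epsilon>0$, no minimizer lies at distance exactly $\epsilon$ from it.

We conclude as in \cite{CL}. If stability fails, there are a small $\epsilon>0$, solutions $\psi_n$ with $\psi_n(0)\to\vp$, and, by continuity, times $\tau_n$ at which $\psi_n(\tau_n)$ is at distance exactly $\epsilon$ from the orbit. By the conservation laws, the functions $\sqrt\lambda\,\psi_n(\tau_n)/\|\psi_n(\tau_n)\|_{L^2}$ form a minimizing sequence for \eqref{min}. By \cite{TTV}, a subsequence converges in $H^1$ after translations. The limit is a minimizer at distance $\epsilon$ from the orbit, a contradiction.

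For \eqref{zk}, the conserved energy $\int\frac12|\nabla\psi|^2-\frac13\psi^3$ is at least $\mathcal E[\psi]$, with equality at $\vp$. The same argument therefore applies to real-valued solutions. \qed

\begin{thebibliography}{99}
\bibitem{AM} F. Alessio, P. Montecchiari, \emph{An energy constrained method for the existence of layered type solutions of NLS equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).
\bibitem{AB} G. Allain, A. Beaulieu, \emph{Singly periodic solutions of a semilinear equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{BS} F. Brock, A. Solynin, \emph{An approach to symmetrization via polarization}, Trans. Amer. Math. Soc. 352 (2000).
\bibitem{CS} X. Cabr\'e, J. Sol\`a-Morales, \emph{Layer solutions in a half-space for boundary reactions}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{CL} T. Cazenave, P.-L. Lions, \emph{Orbital stability of standing waves for some nonlinear Schr\"odinger equations}, Comm. Math. Phys. 85 (1982).
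\bibitem{CR} M. Crandall, P. Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. 8 (1971).
\bibitem{D} E. N. Dancer, \emph{New solutions of equations on $\R^n$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 30 (2001).
\bibitem{DKPW} M. del Pino, M. Kowalczyk, F. Pacard, J. Wei, \emph{The Toda system and multiple-end solutions of autonomous planar elliptic problems}, Adv. Math. 224 (2010).
\bibitem{DEL} J. Dolbeault, M. Esteban, M. Loss, \emph{Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces}, Invent. Math. 206 (2016).
\bibitem{FLS} R. Frank, E. Lenzmann, L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. Math. Suppl. Stud. 7A (1981).
\bibitem{GMX} C. Gui, A. Malchiodi, H. Xu, \emph{Axial symmetry of some steady state solutions to nonlinear Schr\"odinger equations}, Proc. Amer. Math. Soc. 139 (2011).
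\bibitem{HS} S. Hakkaev, A. Stefanov, \emph{Stability of periodic waves for the fractional KdV and NLS equations}, arXiv preprint (2019).
\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).
\bibitem{M} A. Malchiodi, \emph{Some new entire solutions of semilinear elliptic equations on $\R^n$}, Adv. Math. 221 (2009).
\bibitem{TTV} S. Terracini, N. Tzvetkov, N. Visciglia, \emph{The nonlinear Schr\"odinger equation ground states on product spaces}, Anal. PDE 7 (2014).
\bibitem{WY} J. Wei, W. Yang, \emph{Classification of positive solutions of the planar cubic Schr\"odinger equation decaying in one direction}, arXiv:2612.16302 (2026).
\bibitem{W} M. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).
\bibitem{Y1} Y. Yamazaki, \emph{Stability of line standing waves near the bifurcation point for nonlinear Schr\"odinger equations}, Kodai Math. J. 38 (2015).
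\bibitem{Y2} Y. Yamazaki, \emph{Stability for line solitary waves of Zakharov--Kuznetsov equation}, J. Differential Equations 262 (2017).
\end{thebibliography}

\end{document}
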